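\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cut}{\mathrm{cut}}

\title{Deterministic Fully Dynamic Exact Edge Connectivity\\ in Subpolynomial Worst-Case Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains the exact edge connectivity of an $n$-vertex multigraph under edge insertions and deletions in $n^{o(1)}$ worst-case time per update, for every value of the connectivity. The best previous deterministic bounds were $n^{1+o(1)}$ for simple graphs and $\Otil(n^{3/2})$ for multigraphs. We also show that the result does not extend to weighted updates. Under the Orthogonal Vectors Hypothesis, these need $n^{1-o(1)}$ time even in graphs with $\Otil(n)$ edges.
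\end{abstract}

\section{Introduction}

The edge connectivity $\lambda(G)$ of an undirected graph $G$ is the size of its smallest cut. Karger~\cite{Kar00} computed it in randomized near-linear time in 1996. Removing the randomness took two more decades for simple graphs~\cite{KT19}, and longer for multigraphs and weighted graphs~\cite{Li21,HLRW24}. Linear time was reached only recently~\cite{GH26}.

In the \emph{fully dynamic} problem, edges are inserted and deleted, and $\lambda(G)$ must be reported after every update. Thorup~\cite{Tho07} asked whether one can beat recomputation. Goranci, Henzinger, Nanongkai, Saranurak, Thorup and Wulff-Nilsen~\cite{GHN23} showed that one can in simple graphs. They obtained update time $\Otil(n)$ with randomization and $\Otil(m^{1-1/31})$ without it, and asked for better bounds. The best bounds in the literature are due to Kenneth-Mordoch and Krauthgamer~\cite{KK26}. For simple graphs they are $\Otil(n^{12/13})$ randomized, and $n^{1+o(1)}$ worst-case or $\Otil(n)$ amortized deterministic. For multigraphs the bound is $\Otil(n^{3/2})$. Deterministic subpolynomial update time was known only when $\lambda(G)$ is itself subpolynomial~\cite{JST24,EHL26}.

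We remove the restriction on $\lambda(G)$, using neither randomization nor amortization.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected $n$-vertex multigraph that undergoes edge insertions and deletions and never has more than $m=n^{O(1)}$ edges. There is a deterministic algorithm that maintains $\lambda(G)$ exactly, with $(n+m)^{1+o(1)}$ preprocessing time and $n^{o(1)}$ worst-case update time. On request, it lists the edges of a minimum cut in $(\lambda(G)+1)\,n^{o(1)}$ time.
\end{theorem}

Since the algorithm is deterministic, the updates may depend on the cuts it lists. Up to the $o(1)$ term, its update time matches the best deterministic worst-case bound that we know for testing whether $G$ is connected~\cite{CGL20}.

For polynomially bounded integer weights, Theorem~\ref{thm:main} changes a weight by $\Delta$ in $\Delta\cdot n^{o(1)}$ time. Our second result shows that $\Delta$ cannot be improved to $\Delta^{1-\varepsilon}$. In sparse weighted graphs, recomputing after each update is essentially optimal.

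\begin{theorem}\label{thm:lower}
Assume the Orthogonal Vectors Hypothesis, and let $\varepsilon>0$. No algorithm with polynomial preprocessing time and $O(n^{1-\varepsilon})$ amortized update time maintains the minimum cut value of a fully dynamic weighted graph, even if the number of edges and the integer weights are $\Otil(n)$.
\end{theorem}

\subsection{Our Techniques}

We follow Karger's plan~\cite{Kar00} of finding a few trees, one of which crosses a minimum cut at most twice. Suppose that $\lambda(G)\approx L$. Such trees remain good for $\Omega(L)$ updates, and the algorithm of~\cite{KK26} rebuilds them that often. We instead change only $n^{o(1)}$ tree edges per $L$ updates, and spend $L\cdot n^{o(1)}$ time on each change. This raises three difficulties.

First, Karger packs his trees in a random sample of $G$. Li~\cite{Li21} derandomized this step statically. He observed that a small cut is described by few clusters of an expander hierarchy, and that a crude auxiliary graph takes care of all other cuts. We use both ideas, but replace his pessimistic estimators with an explicit rounding rule that can be repaired locally (Sections~\ref{sec:frame} and~\ref{sec:skeleton}).

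Second, removing one tree edge may reroute far more than $L$ edges of $G$. We turn each packed tree into $n^{o(1)}$ trees in which every edge that we may need to cut is used by only $L\cdot n^{o(1)}$ edges of $G$. One of these trees crosses the minimum cut no more often than the original did (Section~\ref{sec:trees}).

Third, one update changes the sizes of many nearly minimum cuts. The cuts determined by two tree paths form a Monge matrix, as Mukhopadhyay and Nanongkai showed~\cite{MN20}; see also~\cite{GMW21}. We observe that a \emph{unit} update changes the row minima of this matrix by a function that is constant on four intervals. Hence its smallest entry can be maintained in polylogarithmic time (Section~\ref{sec:two}).

\subsection{Related Work}

For connectivity at most $\lambda$, de Vos and Christiansen~\cite{dVC25} improved Thorup's deterministic update time to $\Otil(\lambda^{5.5}\sqrt n)$. Jin, Sun and Thorup~\cite{JST24} obtained $n^{o(1)}$ time for $\lambda=(\log n)^{o(1)}$, and El-Hayek, Henzinger and Li~\cite{EHL26} reached superpolylogarithmic $\lambda$. The latter authors also maintain a $(1+o(1))$-approximation for all $\lambda$ in $n^{o(1)}$ amortized time, using random sampling~\cite{EHL25}.

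With insertions only, polylogarithmic amortized time is known for simple graphs~\cite{GHT18}. That paper also reports a conditional lower bound of Nanongkai and Saranurak for weighted graphs. It excludes $O(n^{1-\varepsilon})$ update time together with $O(n^{2-\varepsilon})$ query time. This leaves room for a bound such as $O(\sqrt m)$, which Theorem~\ref{thm:lower} rules out.

\section{Preliminaries}

Graphs may have parallel edges. We write $E(A,B)$ for the set of edges between $A$ and $B$, $\vol(A)$ for the sum of the degrees in $A$, and $\partial S=E(S,V\setminus S)$. A \emph{cut} is a nonempty proper subset $S\subset V$, and its size is $|\partial S|$. The notation $\Otil$ hides polylogarithmic factors, and $\Oh$ hides factors $n^{o(1)}$.

Our trees have node sets $W\supseteq V$ and need not be subgraphs of $G$. A set $X\subseteq W$ \emph{cuts} an edge if it contains exactly one endpoint. An edge $uv$ \emph{covers} the tree edges on the tree path from $u$ to $v$. The \emph{load} of a tree edge is the number of edges of $G$ that cover it. We often use the following fact.
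\begin{equation}\label{eq:parity}
X\text{ cuts }uv\iff uv\text{ covers an odd number of tree edges that $X$ cuts.}
\end{equation}
In particular, if $X$ cuts exactly two tree edges $e,f$, then $|\partial(X\cap V)|$ is the number $\cut(e,f)$ of edges of $G$ that cover exactly one of them. In a rooted tree we name an edge by its lower endpoint $x$, and write $W_x$ for the set of descendants of $x$. Every node is its own ancestor and descendant.

All memory is persistent. We store it in a balanced search tree with path copying, at a cost of $O(\log n)$ per access. A snapshot of a data structure is then a pointer, and it can be read or modified without affecting other snapshots.

\section{Deterministic Algorithm with $n^{o(1)}$ Update Time}

We now prove Theorem~\ref{thm:main}. Until Section~\ref{sec:alg} we fix a real number $L\ge 0.9$ and work with batches. Starting from the edgeless graph, we receive at most $\xi=\lceil\log^{0.01}n\rceil$ batches. Each comes with a bound $k\ge L/100$ on its number of updates. A batch is \emph{promising} if the graphs before and after it are both within $k$ updates of a graph of edge connectivity at least $L$. Our correctness claims hold for all batches. We bound the time and the number of changes only for promising ones.

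\subsection{Algorithmic Tools}

\paragraph{Spanning Forests and Greedy Packings.}
A \emph{greedy packing} of a graph is a sequence of $M$ forests. Each is the minimum spanning forest when the weight of an edge is the number of earlier forests containing it. Ties are broken in a fixed order.

\begin{theorem}[\cite{CGL20}]\label{thm:msf}
A minimum spanning forest can be maintained deterministically in $n^{o(1)}$ worst-case time per edge update.
\end{theorem}

\begin{theorem}[\cite{TK00,Tho07}]\label{thm:pack}
There is a constant $C$ such that, if a graph has $m'$ edges and edge connectivity $c\ge1$, and $M\ge Cc\log m'$, then every edge lies in at most $2.2M/c$ trees of the greedy packing. In any graph, the greedy packing can be maintained with $O(M^2)$ minimum spanning forest updates per edge update.
\end{theorem}

\paragraph{Boundary-Linked Expanders.}
Let $\gamma=2^{\log^{0.9}n}$ and $\phi=2^{-\log^{0.95}n}$. For vertex sets $A\subseteq U$, put
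\[
\mu_U(A)=\phi\,\vol(A)+|E(A,V\setminus U)|/\gamma .
\]
Call $U$ \emph{$s$-linked} if $s\,|E(A,U\setminus A)|\ge\min\{\mu_U(A),\mu_U(U\setminus A)\}$ for all $A\subseteq U$.

\begin{theorem}[\cite{GRST21,Li21}]\label{thm:exp}
There are deterministic algorithms for the following tasks.
\begin{enumerate}
\item[(a)] Partition a vertex set $P$ into $O(1)$-linked sets with at most $\gamma\mu_P(P)$ edges between them, in $\Oh(|P|+\vol(P))$ time.
\item[(b)] Given an $s$-linked set $U$ with $1\le s\le n^{o(1)}$ and $k$ updates of edges incident to $U$, find $P\subseteq U$ such that $U\setminus P$ is $O(s)$-linked after the updates. Before the updates, $\mu_U(P)=O(sk)$ and $|E(P,U\setminus P)|=O(k)$. The time is $\Oh(k+|P|)$.
\end{enumerate}
\end{theorem}

Those papers phrase linkedness as expansion after adding $1/(\gamma\phi)$ loops per boundary edge. To get (a) and (b), add the loops for the current boundary as actual edges. Then apply deterministic boundary-linked decomposition and fully dynamic expander pruning, respectively. Pruning supports $\Omega(\mu_U(U)/s)$ updates, and for larger $k$ we take $P=U$.

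\paragraph{Path Decompositions.}
We use the partition by size of Sleator and Tarjan, with each dashed edge regarded as a path of its own.

\begin{theorem}[\cite{ST83}]\label{thm:st}
The edges of a forest undergoing links and cuts can be kept partitioned into paths, called \emph{strands}, as follows. Every path of the forest shares edges with $O(\log n)$ strands, and for all but at most one of these the shared edges form a prefix or suffix of the strand. A link or cut causes $O(\log n)$ splits and concatenations of strands. Updates, and finding the strands on a path, take $\Otil(1)$ deterministic worst-case time.
\end{theorem}

\subsection{Frames}\label{sec:frame}

We first maintain shallow trees in which every small cut has a short description. The parameter $a=n^{o(1)}$ is fixed below.

\begin{definition}
A \emph{frame} is a rooted tree of depth less than $a$ with leaf set $V$, in which every edge is \emph{rigid} or \emph{soft}. Every node is connected to a leaf by a possibly empty path of rigid edges, and every soft edge has load at most $aL$. A node set is \emph{admissible} if it cuts no rigid edge. The frame \emph{captures} a cut $S$ if some admissible $X$ with $X\cap V=S$ cuts at most $a$ frame edges.
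\end{definition}

A batch \emph{changes} a tree edge if it adds it, removes it, or switches its type. We give an absent edge load zero.

\begin{theorem}\label{thm:frame}
We can maintain $\Oh(1)$ frames such that, whenever $\lambda(G)\ge L$, every cut of size at most $2L$ is captured by one of them. A promising batch takes $\Oh(k)$ time, and in each frame
\begin{equation}\label{eq:recourse}
\sum_{x\text{ changed}}\bigl(L+\load_{\rm old}(x)+\load_{\rm new}(x)\bigr)=\Oh(k).
\end{equation}
\end{theorem}

\paragraph{The Tree.}
All frames share one tree, the expander hierarchy of~\cite{GRST21}. We keep graphs $G_0=G,G_1,\dots,G_t$, where $G_t$ is edgeless. For $i<t$, the vertices of $G_i$ are partitioned into $s$-linked \emph{clusters}, where $s=2^{O(\xi)}$. Contracting the clusters and dropping loops gives $G_{i+1}$. The parent of a vertex is its cluster, and a root lies above the vertices of $G_t$. Each tree edge stores the edges that cover it.

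A batch is processed bottom-up. Suppose that $G_i$ receives $k_i$ edge updates. New vertices start as singleton clusters. For each cluster $U$ that is hit, compute $P$ by Theorem~\ref{thm:exp}(b) and partition $P$ by (a). The set $U\setminus P$ keeps the name of $U$, and empty clusters are deleted. Apart from passing on the $k_i$ updates, we need only update the edges that leave new clusters. Thus $k_{i+1}=O(s\gamma k_i)$.

If $G_t$ now has edges, we append levels by applying (a) to the whole top graph. Each such level multiplies the number of edges by at most $2\gamma\phi$, so a batch appends $O(\log^{0.05}n)$ levels. The depth is therefore at most $h=O(\log^{0.06}n)$, and $(s\gamma)^{O(h)}=n^{o(1)}$.

Put $\alpha=h(s/\phi)(1+s\gamma)^h$. Every cut $S$ extends to a node set $X$ with
\begin{equation}\label{eq:quality}
\sum_{x\text{ cut by }X}\load(x)\le\alpha|\partial S|.
\end{equation}
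To see this, let $S_0=S$. Given $S_i$, put each cluster $U$ on the side that has the larger share of $\mu_U$, obtaining $S_{i+1}$. The smaller shares sum to at most $s|\partial S_i|$. So the vertices that are separated from their parents have total degree at most $(s/\phi)|\partial S_i|$, and $|\partial S_{i+1}|\le(1+s\gamma)|\partial S_i|$. The degree of a vertex of $G_i$ is the load of its tree edge, which gives~\eqref{eq:quality}.

\paragraph{The Rigid Edges.}
We \emph{inspect} a tree edge after a batch if it is new, or if at least $L$ edges began or ceased to cover it in that batch. It is \emph{heavy} if its load exceeded $(2\alpha+\xi)L$ at its last inspection. Heavy edges thus have load above $2\alpha L$, and all others have load at most $(2\alpha+2\xi)L$.

Call the components formed by the heavy edges \emph{hubs}; a hub may be a single node. Let $r=\lceil2\alpha\rceil+h$ and $B=rh+1$. Search each hub depth-first from its top, listing the non-heavy edges that hang below it. Stop when the list has $B$ entries. If the search reaches a leaf in the hub before that, stop and empty the list.

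In frame $j\in\{1,\dots,B\}$, the \emph{anchor} of a hub with a nonempty list is its $j$-th entry, or its last entry if the list is shorter. The rigid edges are the heavy edges and the anchors. Following anchors downward leads to a leaf. We obtain frames by taking for $a$ a multiple of $1000$ that exceeds $2\alpha+2\xi$ and $r+rhB$.

\begin{lemma}[Correctness]
If $\lambda(G)\ge L$ and $|\partial S|\le2L$, then some frame captures $S$.
\end{lemma}
\begin{proof}
Take $X$ from~\eqref{eq:quality}. It cuts no heavy edge. Every tree edge has load at least $L$, except for at most $h$ edges $x$ with $V\subseteq W_x$. Hence $X$ cuts at most $r$ edges. Call a tree edge \emph{active} if $X$ cuts it or an edge below it. At most $rh<B$ edges are active. So there is a $j$ such that no list of length $B$ has an active $j$-th entry.

In frame $j$, go bottom-up and move each anchored hub to the side of the lower end of its anchor. By induction, a hub moves only if its anchor is active. Such a hub has a nonempty list of length less than $B$, so it contains no leaf and has at most $B$ incident non-heavy edges. At most $rh$ hubs move. The resulting set is admissible, still meets $V$ in $S$, and cuts at most $r+rhB$ edges.
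\end{proof}

\begin{lemma}[Running Time]
A promising batch takes $\Oh(k)$ time and satisfies~\eqref{eq:recourse}.
\end{lemma}
\begin{proof}
We have $k_i=\Oh(k)$ on every level. Each level has at most $k+1$ isolated vertices, since $G$ has at most $k+1$ components. So the tree is updated in $\Oh(k)$ time. An edge of $G$ changes its tree path only if it is updated on some level or touches a pruned set. There are $\Oh(k)$ such edges. Hence the added and removed tree edges have total load $\Oh(k)$, and $\Oh(k/L)$ of them have load at least $L/2$.

On one level, the sets $W_x\cap V$ are disjoint. Each of them that is a cut of size below $L/2$ needs more than $L/2$ insertions to reach size $L$, and an insertion helps at most two. As the batch is promising, each level has at most $4k/L+1$ tree edges of load below $L/2$, both before and after the batch. So $\Oh(k/L)$ tree edges are added or removed in all.

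There are also $\Oh(k/L)$ inspections. We recompute a list only if the top of its hub is an old or new ancestor of an endpoint of an added, removed or inspected edge. Each search takes $O(Bh)$ steps, so $\Oh(k/L)$ edges switch type. Such an edge is soft before or after the batch. Its two loads are therefore at most $aL$ plus the change in its load, and these changes sum to $\Oh(k)$.
\end{proof}

\subsection{A Deterministic Skeleton}\label{sec:skeleton}

Fix one frame, with node set $W$. Let $\delta=L/a^{20}$. We build a multigraph in which every edge has weight $\delta$.

\begin{theorem}\label{thm:skeleton}
We can maintain a connected multigraph $H$ on $W$ with these properties.
\begin{enumerate}
\item[(a)] A frame edge $x$ is covered by $\Oh(1+\load(x)/L)$ edges of $H$.
\item[(b)] If $\lambda(G)\ge L$, then every cut of $H$ has weight at least $0.99L$.
\item[(c)] If $X$ is admissible and cuts at most $a$ frame edges, then it cuts weight at most $|\partial(X\cap V)|+0.02L$ in $H$.
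\end{enumerate}
A promising batch takes $\Oh(k)$ time and causes $\Oh(k/L)$ updates to $H$.
\end{theorem}

The frame path of an edge $uv$ of $G$ splits at its highest node into two \emph{halves}, which start at $u$ and at $v$. A half that contains a soft edge \emph{belongs} to the highest such edge. Each soft edge $y$ has some marked nodes in $W_y$, including $y$ itself. These are its \emph{ports}; ports of different soft edges are regarded as distinct. The port of a half belonging to $y$ is the lowest port of $y$ on that half.

If an edge of $G$ covers a changed frame edge, we treat it as deleted and inserted again. We \emph{rebuild} a soft edge $y$ after a batch if at least $\delta$ halves joined or left $y$ in that batch, or if $y$ or an edge below it changed. Rebuilding has two steps, and all first steps are done before any second step.
\begin{enumerate}
\item Discard the old ports of $y$. Mark $y$ and every $x\in W_y$ such that at least $L/a^4$ halves belonging to $y$ start in $W_x$. This gives at most $2a^6$ ports.
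\item For each port $p$ of $y$, record the number $N(p)$ of halves with port $p$. For each other port $q$, record the number $N(p,q)=N(q,p)$ of edges whose ports are $p$ and $q$, storing only nonzero values.
\end{enumerate}
When an edge is removed or ceases to be soft, its ports are discarded. Write $n(p)$ and $n(p,q)$ for the current values of the recorded counts, and let $D=a\delta$. Fewer than $D$ halves have joined or left $y$ since its last rebuild. Hence every recorded count is within $D$ of its current value.

The graph $H$ consists of the following bundles of parallel edges.
\begin{itemize}
\item Each rigid frame edge has a bundle of weight $L$, and each soft one has a bundle of weight $L/(100a)$.
\item If $N(p,q)\ge2D$, then $p$ and $q$ are joined with weight $w(p,q)=\delta\lfloor N(p,q)/\delta\rfloor$. Otherwise $w(p,q)=0$.
\item Each port $p$ of $y$ is joined to the parent of $y$ with weight
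$\max\{0,\ \delta\lfloor N(p)/\delta\rfloor-\sum_q w(p,q)\}$.
\end{itemize}
Call the last two kinds \emph{port edges}, and let $w(p)$ be the total weight of those created for $p$. Then
\begin{equation}\label{eq:counts}
|w(p,q)-n(p,q)|\le3D,\qquad w(p,q)\le2n(p,q),\qquad |w(p)-n(p)|\le2D.
\end{equation}
The first two bounds are immediate. For the third, each edge counted in $N(p,q)$ either still has these ports or has left $y$ since it was counted. One departure accounts for at most one pair, so $\sum_qN(p,q)\le n(p)+D$.

\begin{lemma}[Correctness]
The graph $H$ satisfies (a), (b) and (c).
\end{lemma}
\begin{proof}
Let $X$ be admissible and cut at most $100a$ frame edges. We claim that the port edges it cuts have weight $|\partial(X\cap V)|\pm0.01L$.

First move the start of each half to its port, if it has one. A start changes sides only if it moves across a cut edge $x$. In that case it lies in $W_x$, and $x$ is unmarked for the edge $y$ to which the half belongs. There are at most $100a^2$ such pairs $(x,y)$, each with fewer than $L/a^4+D$ halves. So the size of the cut changes by at most $200L/a^2$.

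Call a port of $y$ \emph{odd} if $X$ separates it from the parent of $y$. The part of a half above its highest soft edge is rigid, and so is a half without a port. Hence a moved edge is cut exactly when it has one odd port. The same holds for port edges, because $w(p,q)>0$ implies $n(p,q)>0$. The two cut values are therefore
\[
\sum_{p\text{ odd}}n(p)-2\!\!\sum_{\{p,q\}\text{ both odd}}\!\!n(p,q)
\qquad\text{and}\qquad
\sum_{p\text{ odd}}w(p)-2\!\!\sum_{\{p,q\}\text{ both odd}}\!\!w(p,q).
\]
Only ancestors of cut edges have odd ports, so there are at most $200a^8$ odd ports. By~\eqref{eq:counts} the two values differ by at most $5D(200a^8)^2=2\cdot10^5L/a^3$. Since $a\ge1000$, the claim follows.

The claim gives (c), as the bundles of at most $a$ soft edges add at most $0.01L$. For (b), a set that cuts a rigid edge or more than $100a$ soft edges already cuts weight $L$. Any other cut of $H$ has leaves on both sides, and the claim applies.

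For (a), consider a frame edge $x$. The port edges of the soft ancestors of $x$ have total weight $O(a^2L)$. Any other port edge covering $x$ joins ports $p$ of $y$ and $q$ of $y'$, where $x$ lies between the parents of $y$ and $y'$. All $n(p,q)$ corresponding edges of $G$ then cover $x$. By~\eqref{eq:counts}, these port edges weigh at most $2\load(x)$ in total. Dividing by $\delta$ proves (a).
\end{proof}

\begin{lemma}[Running Time]
A promising batch takes $\Oh(k)$ time and causes $\Oh(k/L)$ updates to $H$.
\end{lemma}
\begin{proof}
By~\eqref{eq:recourse}, $\Oh(k)$ halves join or leave soft edges and $\Oh(k/L)$ frame edges change. So there are $\Oh(k/L)$ rebuilds, each reading at most $aL$ halves. A rebuild replaces $\Oh(1)$ port edges of $y$. It also adjusts the third kind of bundle at the $\Oh(1)$ ports that these edges lead to. Discarding ports is handled in the same way.
\end{proof}

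\subsection{Trees with Small Loads}\label{sec:trees}

We maintain a greedy packing of $M=\Theta(a^{20}\log n)$ trees in $H$. By Theorems~\ref{thm:msf} and~\ref{thm:pack}, a promising batch takes $\Oh(k/L)$ time and changes $\Oh(k/L)$ of their edges. Fix one of these trees, $T$.

\begin{theorem}\label{thm:trees}
We can maintain $K=\Oh(1)$ trees $T_1,\dots,T_K$ on $W$ that contain all rigid edges of the frame. We call their other edges soft. They have these properties.
\begin{enumerate}
\item[(a)] If $X$ is admissible and cuts at most $a$ frame edges, then for some $j$ it cuts no more edges of $T_j$ than of $T$.
\item[(b)] An edge $g$ of $T_j$ is covered by $\Oh(L+\ell)$ edges of $G$ and $\Oh(1+\ell/L)$ edges of $H$. Here $\ell=0$ if $g$ is soft, and $\ell$ is its load in the frame if $g$ is rigid.
\end{enumerate}
A promising batch takes $\Oh(k/L)$ time and changes $\Oh(k/L)$ edges of these trees.
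\end{theorem}

By Theorem~\ref{thm:skeleton}(a), each soft frame edge is covered by at most $\beta=\Oh(1)$ edges of $T$. Put $K=a+a^2\beta+1$.

We work bottom-up through the nodes $y$ that are soft edges or the root. For each, we partition $W_y$ into \emph{blocks}. Every block induces a tree in every $T_j$, and no edge of $T$ joins two blocks of $y$. Since $T$ is connected, a soft $y$ has at most $\beta$ blocks, and the root has one.

The \emph{core} of $y$ is its component under the rigid edges. The \emph{atoms} at $y$ are the blocks of the soft edges $z$ that hang directly below the core. The \emph{base} of an atom is the parent of its $z$. Two atoms are adjacent if an edge of $T$ joins them. At most $\beta$ edges of $T$ leave an atom.

We partition the atoms into connected \emph{groups} of fewer than $2K$ atoms. A group is \emph{large} if it has at least $K$ atoms, and \emph{small} otherwise. We require that no two small groups be adjacent, which is achieved by merging such groups greedily. Every $T_j$ contains the rigid edges of the core and, for each group, edges of $T$ that form a spanning tree on its atoms. We then add the following edges.
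\begin{enumerate}
\item[(1)] For each large group, $T_j$ joins a node of its $j$-th atom to the base of that atom.
\item[(2)] For each small group that has an edge of $T$ to the core or to a large group, every $T_j$ receives one such edge.
\item[(3)] The remaining small groups are \emph{free}. No edge of $T$ joins a free group to the rest of $W_y$, so there are at most $\beta$ of them. The \emph{parts} of $W_y$ are the free groups and one main part, which contains everything else. Two parts are \emph{close} if at least $K$ frame edges join them. Choose a spanning forest of this relation. For each of its pairs, $T_j$ receives the $j$-th frame edge between the two parts.
\end{enumerate}
The components of the forest in (3) give the blocks of $y$. At most $\rho=K(\beta+1)^2+1$ frame edges leave a block, and all of them are soft.

\begin{lemma}[Correctness]
The trees satisfy (a) and (b).
\end{lemma}
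\begin{proof}
Given a set $X$, call an atom \emph{irregular} if $X$ separates one of its nodes from its base.

For (a), an edge added by rule (1) is cut only if its atom is irregular. Irregular atoms are blocks of ancestors of cut frame edges, so there are at most $a^2\beta$ of them. Each atom is used for at most one index $j$. Likewise, rule (3) uses each frame edge for at most one index, since afterwards that edge lies inside a block. So for some $j$, the set $X$ cuts no edge added by (1) or (3). All other edges of $T_j$ are rigid or belong to $T$.

For (b), let $X$ be one side of $T_j-g$. It cuts no rigid edge other than possibly $g$. We show that it cuts $\Oh(1+\ell/L)$ soft frame edges. Then (b) follows from~\eqref{eq:parity} and Theorem~\ref{thm:skeleton}(a).

For a cut soft frame edge, take the lowest $y$ that has a block containing both endpoints. This block is connected in $T_j$, so it contains $g$. This leaves at most $a$ choices of $y$. The frame edge joins two atoms at $y$ with the same base, or an atom and its base. Hence it leaves an irregular atom. Each atom has at most $\rho$ leaving frame edges, so it suffices to count irregular atoms at $y$.

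The free groups have $\Oh(1)$ atoms. The main part consists of the core and of \emph{branches}, each attached to the core by one edge. A branch is a small group, or a large group with the small groups attached to it, so it has $O(K^2\beta)$ atoms. If $g$ is not in the core, then the core lies on one side of $X$. Only a branch that contains $g$, or is attached by $g$, can then have irregular atoms.

If $g$ is in the core, every branch lies on the side of its point of attachment. A branch with an irregular atom must then use an edge of $T$, possibly its attaching edge, that covers $g$ in the frame. There are $\Oh(1+\ell/L)$ such edges.
\end{proof}

\begin{lemma}[Running Time]
A promising batch takes $\Oh(k/L)$ time and changes $\Oh(k/L)$ edges of the trees $T_j$.
\end{lemma}
\begin{proof}
Each frame edge stores the edges of $T$ that cover it. Each block stores one of its nodes and the edges of $T$ and of the frame that leave it. Each atom points to its group, and each free group to its block. All other groups lie in the block of the core. So the blocks containing a given node are found in $O(a)$ steps, by climbing the frame.

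Consider the changed frame edges, and the edges of $T$ that are inserted, are deleted, or cover a changed frame edge. By~\eqref{eq:recourse} and Theorem~\ref{thm:skeleton}(a), there are $\Oh(k/L)$ of them. Call the old and new ancestors of their endpoints \emph{touched}. If $y$ is untouched, the frame below $y$ and all edges of $T$ incident to $W_y$ are unchanged, so we keep its blocks.

Discard the blocks of touched nodes, and break every group containing a discarded atom into singletons. A surviving group is still connected and still hangs from a single core, because its edges are unchanged. Now process the touched nodes bottom-up, with new atoms as singleton groups. Two surviving small groups are not adjacent, so every merged group contains one of the $\Oh(k/L)$ singletons. The merges therefore involve $\Oh(k/L)$ atoms.

Rules (1) and (2) need to be reapplied only to new groups and to neighbors of new or broken groups. Finally, we find the free groups at a touched $y$ from the at most $\beta$ edges of $T$ leaving $W_y$. Rule (3) reads only the frame edges leaving their atoms, so it takes $\Oh(1)$ time.
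\end{proof}

\subsection{Fully Dynamic 2-Respecting Cuts}\label{sec:two}

A matrix $A$ is \emph{Monge} if $A(i,j)+A(i',j')\le A(i,j')+A(i',j)$ whenever $i<i'$ and $j<j'$. We write $[\,\cdot\,]$ for the indicator of a condition.

\begin{lemma}\label{lem:monge}
Let $A(i,j)=u_i+v_j$, where $u$ and $v$ are fixed integer arrays of length $n^{O(1)}$ that answer range minimum queries in $\Otil(1)$ time. An update adds or subtracts one of
\[
[i\ge\sigma],\qquad[j\ge\tau],\qquad\bigl|[i\ge\sigma]-[j\ge\tau]\bigr|,
\]
and keeps $A$ Monge. A minimum entry of $A$ can be maintained with $\Otil(1)$ initialization time and $\Otil(1)$ worst-case update time.
\end{lemma}
\begin{proof}
A two-dimensional range tree over the updates evaluates any entry in $\Otil(1)$ time. If a column interval $J$ lies to the left of an interval $J'$, the Monge inequality shows that
\begin{equation}\label{eq:mono}
\min_{j\in J}A(i,j)-\min_{j\in J'}A(i,j)\quad\text{is nondecreasing in }i.
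\end{equation}

We first support queries for the row minimum $F(i)=\min_jA(i,j)$, in the manner of Overmars and van Leeuwen~\cite{OvL81}. Take an implicit balanced binary tree on the columns. If no threshold $\tau$ has ever split the range of a node, then a minimum of $v$ in that range is optimal for every row. Every other node stores the row at which the optimum passes from its left child to its right child; this row exists by~\eqref{eq:mono}. One descent then finds the minimum of a row within any node. An update preserves the stored row of every node whose range it does not split. We recompute the other $O(\log n)$ nodes bottom-up by binary search.

Next consider how an update changes $F$. On each of the row ranges $i<\sigma$ and $i\ge\sigma$, it adds a constant and possibly $\pm[j\ge\tau]$. Let $d(i)$ be the difference in~\eqref{eq:mono} for $J=\{j<\tau\}$ and $J'=\{j\ge\tau\}$. As the entries are integers, adding $[j\ge\tau]$ raises $F(i)$ by $[d(i)\ge1]$, and subtracting it lowers $F(i)$ by $[d(i)\ge0]$. So the change in $F$ is constant on each of at most four intervals. We find these by binary search, comparing with a snapshot taken before the update.

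Finally, take an implicit balanced tree on the rows, in which each node holds a row minimizing $F$ in its range. The default is a minimum of $u$. This row remains valid if the range lies within one of the four intervals. We recompute the other $O(\log n)$ nodes from their children.
\end{proof}

Fix a tree $T'$ from Theorem~\ref{thm:trees}. For the rest of this subsection, loads and covering refer to $T'$. Every node is rigidly connected to a vertex of $V$. So one soft edge of $T'$, or a pair of them, always defines a cut of $G$.

\begin{theorem}\label{thm:two}
We can maintain a smallest member of a family of cuts of $G$. The family contains the cut of every soft edge of $T'$, and the cut of every pair of soft edges that are covered by a common edge of $H$. A promising batch takes $\Oh(k)$ time. After the last batch, each further update of $G$ takes $\Oh(1)$ time and leaves the family unchanged.
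\end{theorem}

We keep the strands of $T'$ (Theorem~\ref{thm:st}) in balanced binary trees. These support ranks, range additions and range minima for the loads of the soft edges. This handles the cuts of single edges. A \emph{piece} of a tree path is the set of soft edges it shares with one strand, if that set is nonempty. A piece is \emph{inner} if it contains neither the first nor the last soft edge of its strand. Every path has $O(\log n)$ pieces, and at most one of them is inner.

We can list the $q$ edges of $G$ that cover a tree edge $g$ in $\Oh(1+q)$ time. For this, maintain a minimum spanning forest of $T'\cup G$ that prefers $T'$. Delete $g$, keep deleting the replacement edge until there is none, and then reinsert everything. We do the same for $H$.

\paragraph{Items.}
An \emph{item} consists of two sequences of soft edges such that $e_1,\dots,e_p,f_q,\dots,f_1$ lie in this order on a tree path. Its matrix is $A(i,j)=\cut(e_i,f_j)$. An edge of $G$ that meets only one sequence covers an interval of it. An edge that meets both covers suffixes of both, and contributes $|[i\ge\sigma]-[j\ge\tau]|$. Hence $A$ is Monge, and an edge update amounts to at most two updates in Lemma~\ref{lem:monge}.

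To create an item, let $u$ and $v$ be snapshots of the loads. For each edge covering both $e_p$ and $f_q$, add the correction
\[
-2[i\ge\sigma][j\ge\tau]=\bigl|[i\ge\sigma]-[j\ge\tau]\bigr|-[i\ge\sigma]-[j\ge\tau].
\]
This takes $\Oh(L)$ time by Theorem~\ref{thm:trees}(b). We keep two kinds of items.
\begin{itemize}
\item Each node in the balanced tree of a strand has a \emph{node item}. It pairs the soft edges of the node's two children, if both have some.
\item Each edge of $H$ has a \emph{skeleton item} for every pair of pieces of its tree path.
\end{itemize}
Node items contain all pairs of soft edges on a common strand. Skeleton items contain the other required pairs.

The \emph{key} of an item is the size of its smallest cut. A skeleton item that involves an inner piece is stored at one edge $e$ of that piece, in a heap ordered by key minus $\load(e)$. The strand maintains the minimum, over its edges, of the load plus the top of the heap. Changing $\load(e)$ thus shifts all keys stored at $e$. The other items, and the minima of the strands, are kept in one global heap.

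\paragraph{Updating an Edge of $G$.}
Compute the pieces of its tree path. Call the first and last edge of each piece \emph{special}. Take out the node items whose range contains a special edge, and all items of the edges of $H$ that cover a special edge. Add $\pm1$ to the loads on the pieces. Then apply the update to each item taken out, change its key by the change in its minimum entry, and put it back.

\begin{lemma}[Correctness]
The matrix stored in each item equals its true matrix up to an additive constant, and all keys are correct.
\end{lemma}
\begin{proof}
Only the items that are not taken out need an argument. The updated edge covers all or none of the soft edges of such a node item. In both cases its cuts keep their sizes.

Now let $g$ be an edge of $H$ that covers no special edge. If $g$ and the updated edge cover no common soft edge, the items of $g$ are unaffected. Otherwise their paths meet in a subpath without special edges. Its soft edges lie strictly inside one piece of the updated edge. They therefore form an entire piece of $g$, and this piece is inner.

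The updated edge covers that piece completely and meets no other piece of $g$. So the items of $g$ that involve the inner piece shift by $\pm1$, and its other items are unchanged. The range addition has exactly this effect on the keys.
\end{proof}

\begin{lemma}[Running Time]
An edge update takes $\Oh(1)$ time, and a promising batch takes $\Oh(k)$ time.
\end{lemma}
\begin{proof}
An update has $O(\log n)$ special edges. Each lies in $O(\log n)$ node items and is covered by $\Oh(1)$ edges of $H$. This proves the first claim.

We process a batch in three steps, treating a switch of type as a removal followed by an addition.

First, withdraw the edges of $G$ and $H$ that are deleted or that cover a removed edge of $T'$. A removed rigid edge is a changed frame edge. So by Theorem~\ref{thm:trees} and~\eqref{eq:recourse}, we withdraw $\Oh(k)$ edges of $G$ and $\Oh(k/L)$ edges of $H$. All remaining edges keep their tree paths.

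Second, perform the cuts and then the links. They cause $\Oh(k/L)$ splits and concatenations of strands, each of which replaces $O(\log n)$ node items. Such an operation can alter the pieces of an edge of $H$, or which piece is inner, only if that edge covers the nearest soft edge on one side of the junction. We withdraw these $\Oh(1)$ edges beforehand. During this step, no load exceeds its old value.

Third, insert the missing edges of the new $G$, and then create the items for the missing edges of the new $H$. In all, we perform $\Oh(k)$ edge updates and create $\Oh(k/L)$ items at cost $\Oh(L)$ each.
\end{proof}

\subsection{The Algorithm}\label{sec:alg}

The \emph{instance} for $L$ maintains all frames. For each frame it maintains the skeleton and its packing, and for each packed tree the trees $T_j$. It runs Theorem~\ref{thm:two} on each of these $\Oh(1)$ trees, and reports the smallest cut found.

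\begin{lemma}\label{lem:family}
If $\lambda(G)\ge L$ after a batch, then every cut $S$ of size at most $1.1L$ belongs to one of the families of the instance.
\end{lemma}
\begin{proof}
Some frame captures $S$ through a set $X$. In the skeleton of that frame, $X$ cuts weight at most $1.12L$, and every cut has weight at least $0.99L$. By Theorem~\ref{thm:pack}, $X$ cuts on average at most $2.2\cdot1.12/0.99<3$ edges of a packed tree. By Theorem~\ref{thm:trees}(a), it cuts at most two edges of some $T_j$, and these are soft.

If it cuts one edge, we are done. Suppose that it cuts two. Each is covered by skeleton edges of weight at least $0.99L$. If no skeleton edge covered both, then by~\eqref{eq:parity} the set $X$ would cut weight at least $1.98L$.
\end{proof}

It remains to turn batches into single updates. We use the multi-level rebuilding scheme of~\cite{NS17}, in a form adapted to promising batches.

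\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:msf} detects the case $\lambda(G)=0$. For the other cases, we run the following scheme for each of the $O(\log n)$ values $L=1.05^j\le m$ with $j\ge-1$.

Let $G^{(t)}$ be the graph after $t$ updates. Put $b=\lceil(n+m)^{1/\xi}\rceil=n^{o(1)}$ and $k_i=4b^{i+1}$. For every level $i\in\{0,\dots,\xi-1\}$ and every multiple $t$ of $b^i$, we build a \emph{version} $(i,t)$ of the instance for $G^{(t)}$. The work is spread evenly over updates $t,\dots,t+b^i-1$.

On the top level, we insert all of $G^{(t)}$ as a first batch with bound $k_{\xi-1}$. On a lower level, we start from a snapshot of version $(i+1,t')$, where $t'=b^{i+1}(\lfloor t/b^{i+1}\rfloor-1)$. That version is already complete, and $t-t'<2b^{i+1}$. If $k_i>L/100$, we apply the missing updates as a batch with bound $k_i$. Otherwise we apply them one at a time, as at the end of Theorem~\ref{thm:two}. All versions with $t\le0$ are the top-level version for $G^{(0)}$, which is built during preprocessing.

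Each construction is allowed the $\Oh(k_i)$ time that a promising batch or $k_i$ single updates may need. If it runs longer, we abandon it and all versions derived from it. The update time is therefore $\Oh(\xi b)=n^{o(1)}$ in the worst case. The preprocessing time is $\Oh(b^\xi)=\Oh(n+m)$.

At time $t$, we return the smallest cut reported by a surviving version $(0,t)$, over all $L$. Every reported value is the size of a cut of $G^{(t)}$. So it suffices to show that one version reports $\lambda(G^{(t)})$.

Choose $L$ with $1.01L\le\lambda(G^{(t)})\le1.09L$, and follow the chain of versions that leads to $(0,t)$. The graphs before and after its level-$i$ step are within $k_i$ updates of $G^{(t)}$. On the top level this holds because $k_{\xi-1}\ge4m$. Hence all batches in the chain are promising, and $(0,t)$ survives.

The graph after the last batch in the chain is within $L/100$ updates of $G^{(t)}$. Its edge connectivity is thus at least $L$, and a minimum cut of $G^{(t)}$ has size at most $1.1L$ in it. By Lemma~\ref{lem:family}, that cut is in one of the families. It stays there during the remaining single updates, so this version reports $\lambda(G^{(t)})$.

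To list a minimum cut, use the same $L$, and list the edges that cover exactly one of the reported tree edges. These tree edges are soft and have load $\Oh(L)$, so this takes $\Oh(\lambda(G^{(t)}))$ time.
\end{proof}

\section{Almost-Linear Lower Bound for Weighted Updates}

The Orthogonal Vectors problem gives two sets $\mathcal A,\mathcal B\subseteq\{0,1\}^d$ of size $N$. It asks whether $\langle x,y\rangle=0$ for some $x\in\mathcal A$ and $y\in\mathcal B$. The Orthogonal Vectors Hypothesis states that for every $\varepsilon>0$ there is a $c$ such that $O(N^{2-\varepsilon})$ time does not suffice for $d=c\log N$. It follows from the Strong Exponential Time Hypothesis~\cite{Wil05}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Append $d$ zeros to each $x\in\mathcal A$, and append to each $y\in\mathcal B$ its complement. Inner products are unchanged, and every $y$ now has $d$ ones and $d$ zeros.

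For vectors $x_1,\dots,x_q\in\mathcal A$, we build the following graph. Put $x_0=x_{q+1}=0$ and $Z=d(2q+4)+1$.
\begin{itemize}
\item Take a path $p_0,\dots,p_q$, in which $p_{i-1}p_i$ has weight $Z+\|x_i\|_1$.
\item For each of the $2d$ coordinates $j$, add a vertex $z_j$. Join it to every $p_i$ with weight $2+x_{i+1,j}-x_{i,j}\in\{1,2,3\}$.
\item To encode $y$, add an edge of weight $2Z$ from $z_j$ to $p_q$ if $y_j=1$, and to $p_0$ otherwise.
\end{itemize}
Switching to another $y$ takes $O(d)$ updates.

A cut of weight below $2Z$ contains no edge of weight $2Z$, and therefore contains exactly one path edge, say $p_{i-1}p_i$. The weights at $z_j$ telescope. They contribute $2i+x_{i,j}$ if $y_j=1$, and $2q+2-2i-x_{i,j}$ if $y_j=0$. Each case occurs $d$ times, so the terms $2i$ cancel. The cut has weight
\[
Z+d(2q+2)+2\langle x_i,y\rangle<2Z .
\]
Hence the minimum cut value determines $\min_i\langle x_i,y\rangle$.

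Suppose that an algorithm has preprocessing time $O(n^p)$, where $p\ge1$, and amortized update time $O(n^{1-\varepsilon})$, where $\varepsilon<1$. Split $\mathcal A$ into sets of at most $q=\lceil N^{1/p}\rceil$ vectors, padded by repetition to size $q$. Each graph has $n=\Theta(q)$ vertices, $O(n\log n)$ edges and weights $O(n\log n)$. Running through all $y\in\mathcal B$ in every graph takes
\[
O\bigl((N/q)(q^p+Ndq^{1-\varepsilon})\bigr)=\Otil(N^{2-\varepsilon/p})
\]
time, for every constant $c$. This contradicts the hypothesis.
\end{proof}

In this reduction, the path and the edges of weight $2Z$ form a spanning tree that the minimum cut crosses once. The same bound thus holds for maintaining the minimum 1-respecting or 2-respecting cut of a dynamic spanning tree in a weighted graph. For weighted graphs, this gives a conditional negative answer to the question about dynamic 2-respecting cuts raised in~\cite{GHN23}.

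\section{Concluding remarks and open problems}

Exact edge connectivity can be maintained deterministically in subpolynomial worst-case time. For weighted updates, the Orthogonal Vectors Hypothesis excludes even $O(n^{1-\varepsilon})$ time. Two questions seem natural.
\begin{enumerate}
\item[(1)] \emph{Can a deterministic algorithm achieve polylogarithmic amortized time?} Our subpolynomial factors come from the expander hierarchy, the spanning forest structure and the rebuilding scheme. The main missing ingredient appears to be a dynamic frame with $a=\Otil(1)$.
\item[(2)] \emph{Does Theorem~\ref{thm:main} extend to hypergraphs of bounded rank?} Our proof relies on a tree that the minimum cut crosses at most twice, and tree packings in hypergraphs give a weaker guarantee.
\end{enumerate}

{\small
\begin{thebibliography}{99}
\bibitem{CGL20} J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, and T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
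\bibitem{dVC25} T. de Vos and A. B. G. Christiansen. Tree-packing revisited: Faster fully dynamic min-cut and arboricity. SODA 2025. arXiv:2405.09141.
\bibitem{EHL25} A. El-Hayek, M. Henzinger, and J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025. arXiv:2412.15069.
\bibitem{EHL26} A. El-Hayek, M. Henzinger, and J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026. arXiv:2512.13105.
\bibitem{GMW21} P. Gawrychowski, S. Mozes, and O. Weimann. A note on a recent algorithm for minimum cut. SOSA 2021. arXiv:2008.02060.
\bibitem{GH26} I. Gholami and M. Hajiaghayi. Linear minimum cut and near-linear single-source shortest paths. arXiv:2611.34911, 2026.
\bibitem{GHN23} G. Goranci, M. Henzinger, D. Nanongkai, T. Saranurak, M. Thorup, and C. Wulff-Nilsen. Fully dynamic exact edge connectivity in sublinear time. SODA 2023. arXiv:2302.05951.
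\bibitem{GHT18} G. Goranci, M. Henzinger, and M. Thorup. Incremental exact min-cut in polylogarithmic amortized update time. \emph{ACM Trans. Algorithms}, 14(2), 2018.
\bibitem{GRST21} G. Goranci, H. R\"acke, T. Saranurak, and Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021.
\bibitem{HLRW24} M. Henzinger, J. Li, S. Rao, and D. Wang. Deterministic near-linear time minimum cut in weighted graphs. SODA 2024.
\bibitem{JST24} W. Jin, X. Sun, and M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.
\bibitem{Kar00} D. R. Karger. Minimum cuts in near-linear time. \emph{J. ACM}, 47(1), 2000.
\bibitem{KT19} K. Kawarabayashi and M. Thorup. Deterministic edge connectivity in near-linear time. \emph{J. ACM}, 66(1), 2019.
\bibitem{KK26} Y. Kenneth-Mordoch and R. Krauthgamer. Fully dynamic edge connectivity in $\Otil(n^{12/13})$ time. arXiv:2607.10689, 2026.
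\bibitem{Li21} J. Li. Deterministic mincut in almost-linear time. STOC 2021.
\bibitem{MN20} S. Mukhopadhyay and D. Nanongkai. Weighted min-cut: Sequential, cut-query, and streaming algorithms. STOC 2020.
\bibitem{NS17} D. Nanongkai and T. Saranurak. Dynamic spanning forest with worst-case update time: Adaptive, Las Vegas, and $O(n^{1/2-\epsilon})$-time. STOC 2017.
\bibitem{OvL81} M. H. Overmars and J. van Leeuwen. Maintenance of configurations in the plane. \emph{J. Comput. Syst. Sci.}, 23(2), 1981.
\bibitem{ST83} D. D. Sleator and R. E. Tarjan. A data structure for dynamic trees. \emph{J. Comput. Syst. Sci.}, 26(3), 1983.
\bibitem{Tho07} M. Thorup. Fully-dynamic min-cut. \emph{Combinatorica}, 27(1), 2007.
\bibitem{TK00} M. Thorup and D. R. Karger. Dynamic graph algorithms with applications. SWAT 2000.
\bibitem{Wil05} R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theor. Comput. Sci.}, 348(2--3), 2005.
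\end{thebibliography}
}

\end{document}
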